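\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\cN}{\mathcal{N}}

\title{\bf Low-Degree Indistinguishability Implies\\ Closeness to Bounded Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study what a bound on the low-degree likelihood ratio implies about a distribution. Let $Q$ be a product distribution on $n$ coordinates and let $P$ be arbitrary. Let $\delta_D$ be the largest gap between the $P$-mean and the $Q$-mean of a degree-$D$ polynomial, measured in standard deviations under $Q$. Bounds on $\delta_D$ are standard evidence of average-case hardness, but it has been an open problem to turn them into lower bounds against standard classes of algorithms. We prove the following.
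\begin{enumerate}
\item If $Q$ is uniform on the cube, then $P$ is within statistical distance $5\delta_D$ of an \emph{exactly} $k$-wise independent distribution, for $D=k^{O(1)}$. The best previous bound was $e^k\delta_k$. If $\delta_D$ is merely bounded, then $P$ is contiguous to a $k$-wise independent distribution.
\item The same holds, up to an additive $1/n$, for every product distribution on finite alphabets. Here $D=(k\log(n/\alpha))^{O(1)}$, where $\alpha$ is the least probability of a symbol.
\item Consequently, low-degree bounds rule out every test that is fooled by bounded independence. This covers $\mathrm{AC}^0$ circuits, halfspaces and quadratic threshold functions, with no noise or symmetry assumption. In the presence of noise it also covers multi-pass streaming algorithms.
\end{enumerate}
Thus low-degree indistinguishability and bounded independence are the same hypothesis, up to a polynomial change in the degree and a vanishing statistical distance.
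\end{abstract}

\section{Introduction}

Many statistical problems ask whether an input contains a planted structure or is pure noise. Examples include community detection, planted constraint satisfaction and planted dense subgraph. There is often a range of parameters in which the structure can be detected, but no efficient algorithm for detecting it is known. The most widely used way to predict this range is the \emph{low-degree method} \cite{BHKKMP19,HS17,Hopkins18}; see \cite{KWB22} for a survey.

Formally, there is a \emph{null} distribution $Q=Q_1\times\cdots\times Q_n$ on a finite product space and a \emph{planted} distribution $P$ on the same space. A function has \emph{degree at most $D$} if it is a sum of functions of at most $D$ coordinates each. For binary coordinates this is the usual polynomial degree. Define
\[
\delta_D=\delta_D(P,Q)=\max\{\E_Pu-\E_Qu\ :\ \deg u\le D,\ \Var_Q[u]\le1\}.
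\]
Equivalently, $\delta_D=\|L^{\le D}-1\|_{L_2(Q)}$, where $L^{\le D}$ is the projection of the likelihood ratio $L=dP/dQ$ to degree $D$. If $\delta_D=o(1)$ for large $D$, the method predicts that no efficient test has a constant advantage. If $\delta_D=O(1)$, it predicts that no efficient test succeeds with probability tending to $1$.

These predictions are not theorems. The quantity $\delta_D$ compares the mean of a polynomial with its standard deviation, and the latter may be dominated by exponentially rare inputs. Hsieh, Kane, Kothari, Li, Mohanty and Tiegel \cite{HKKLMT26} recently highlighted the question of whether a bound on $\delta_D$ rules out any interesting class of algorithms. They obtained such implications for noisy, permutation-invariant distributions.

Much more is known in the exact case. A distribution $\mu$ is \emph{$k$-wise independent} (with respect to $Q$) if its marginal on any $k$ coordinates equals that of $Q$, that is, if $\delta_k(\mu,Q)=0$. Such distributions fool many classes of tests. We show that the approximate case reduces to the exact one.

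\subsection{Results and Techniques}

Figure~\ref{fig:results} lists our bounds. The subsections below describe each result, the ideas behind it and the closest earlier work.

\begin{figure}[ht]
\begin{center}\small
\begin{tabular}{|l|l|l|l|}
\hline
Quantity & null & degree $D$ & bound\\
\hline
distance to $k$-wise independence \cite{OZ18} & uniform & $k$ & $e^k\delta_D$\\
\hline
distance to $k$-wise independence & uniform & $k^{O(1)}$ & $5\delta_D$\\
\hline
distance to $k$-wise independence & product & $(k\log(n/\alpha))^{O(1)}$ & $5\delta_D+1/n$\\
\hline
advantage of depth-$d$, size-$m$ circuits & binary product & $(\log(mn/\alpha))^{O(d)}$ & $5\delta_D+2/n$\\
\hline
advantage of quadratic thresholds & uniform & $\eps^{-O(1)}$ & $5\delta_D+\eps$\\
\hline
advantage of $p$-pass, $s$-bit streaming & product & $(ps\log(n/\alpha)/\eta)^{O(1)}$ & $5\delta_D+2/n$\\
\hline
\end{tabular}
\caption{\small Summary of bounds. The first row is previous work. In the last row only, each coordinate of $P$ is resampled from $Q$ with probability $\eta$.}\label{fig:results}
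\end{center}
\end{figure}

\subsubsection{Closeness to bounded independence}

Our main result, Theorem~\ref{thm:main}, says that every distribution on the cube is within distance $5\delta_D$ of a $k$-wise independent one, for $D=k^{O(1)}$. Bounds on this distance go back to Alon, Goldreich and Mansour \cite{AGM03} and Alon et al.\ \cite{AAKMRX07}. The best previous bound, $e^k\delta_k$, is due to O'Donnell and Zhao \cite{OZ18}. In planted problems $\delta_k$ is usually no smaller than $n^{-O(1)}$, so their bound yields at most $O(\log n)$-wise independence. This is too little for the known theorems on circuits. Our bound yields $n^{\Omega(1)}$-wise independence whenever $\delta_D=o(1)$ for some $D=n^{\Omega(1)}$.

By duality, it suffices to bound $\E_P\min(q,1)-\E_Qq$ for nonnegative polynomials $q$ of degree $k$. Replacing $\min(q,1)$ by $q$ gives the bound $\delta_k\|q\|_2$. But $q$ can be heavy-tailed, with $\|q\|_2$ exponentially larger than $\E q$, and this is the source of the factor $e^k$. We construct instead a polynomial $u\ge\min(q,1)$ of degree $k^{O(1)}$ whose mean is at most $\E q$ and whose second moment is at most $25\,\E q$.

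The plan comes from the work of Kane, Nelson and Woodruff \cite{KNW08} on norm estimation in data streams. They control a bounded holomorphic function of a heavy-tailed sum under limited independence. Their proof has two parts. The rare large summands are isolated by a low-degree approximation to their indicator, obtained by truncated inclusion-exclusion. On what remains, the holomorphic function is replaced by a Taylor polynomial, with the remainder bounded by an even power. We apply this plan to $q$. The second part carries over directly (Lemma~\ref{lem:taylor}). The first does not, because $q$ is not a sum of independent terms, and most of our work goes into replacing it.

We replace $q$ by a local average $W\ge q/O(k^2)$ whose finite differences, in random noise directions, are small compared with $W$ itself. We then show that after a random restriction, almost every point lies in a large subcube on which $W$ is nearly constant. These subcubes form a narrow DNF, so H\aa stad's switching lemma applies. It follows that $e^{-W}$ has an exponentially small Fourier tail. A second Taylor expansion, in a complex noise parameter, upgrades this to an approximation in $L_{10}$. The resulting polynomial is accurate enough to cancel the heavy tail of $q$.

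The exponent in $D=k^{O(1)}$ that our proof gives is in the hundreds, and we have not tried to optimize it. In particular, we say nothing sharp about the regime $D=(\log n)^{1+o(1)}$.

\subsubsection{Other product distributions}

The null distribution is often not uniform; a sparse random graph is the main example. In Section~\ref{sec:product} we extend the theorem to all product distributions on finite alphabets by encoding each symbol with random bits. For larger alphabets, our notion of degree is the coordinate degree studied by Kunisky \cite{Kunisky24}. We do not treat Gaussian null distributions.

\subsubsection{Lower bounds for circuits, thresholds and streaming algorithms}

Any theorem stating that bounded independence fools a class of tests now gives a theorem about the low-degree method. In Section~\ref{sec:lower} we apply this to $\mathrm{AC}^0$ \cite{Braverman10,HarshaS19}, to threshold functions \cite{DGJSV10,DKN10} and, in the presence of noise, to streaming algorithms \cite{FK18}. As an example, below the Kesten--Stigum threshold the stochastic block model is contiguous to an $n^{\Omega(1)}$-wise independent random graph. Circuits of depth $d$ and size $\exp(n^{\Omega(1/d)})$ therefore cannot detect it reliably.

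\subsection{Other Previous Work}

Hopkins \cite{Hopkins18} conjectured that low-degree bounds rule out all efficient tests for noisy, permutation-invariant problems. Holmgren and Wein \cite{HW21} and Buhai, Hsieh, Jain and Kothari \cite{BHJK25} gave counterexamples to versions of the conjecture using distributions with bounded independence. Our theorem shows that this is essentially the general case. Brennan et al.\ \cite{BBHLS21} related the low-degree method to statistical queries. The way in which approximate independence is measured matters: Aaronson \cite{Aaronson11} showed that pointwise almost $k$-wise independence does not fool $\mathrm{AC}^0$.

Several ingredients of our proof have precedents. The duality is that of sandwiching polynomials \cite{Bazzi09}. Multiplying by a low-degree approximation to the indicator of a bad event is central to Braverman's proof \cite{Braverman10}. Local flatness of polynomials under small noise was used in Gaussian space by O'Donnell, Servedio and Tan \cite{OST20} and by Kelley and Meka \cite{KM22}. Deriving Fourier tails from a switching lemma is due to Linial, Mansour and Nisan \cite{LMN93}. The kernel in Lemma~\ref{lem:taylor} is an instance of FT-mollification \cite{KNW10,DKN10}. Lemma~\ref{lem:heat} is a form of the heat smoothing inequality of Mendel and Naor \cite{MN14} (see also \cite{EI20}), and we include a proof.

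\subsection{Notation}

Logarithms are to base $2$, and $t_+=\max(t,0)$. Throughout, $k\ge2$ is an integer and implied constants are absolute. On $\{-1,1\}^n$, norms and unmarked expectations refer to the uniform distribution. We write $f=\sum_S\hat f(S)\chi_S$ for the Fourier expansion and $x\xi$ for the coordinatewise product.

For $t\ge0$, let $\cN_t$ be the law of a vector of independent signs, each with mean $e^{-t}$. The product of independent samples from $\cN_t$ and $\cN_{t'}$ has law $\cN_{t+t'}$. Define
\[
T_tf(x)=\E_{\xi\sim\cN_t}f(x\xi),\qquad
R_\tau=\int_0^\infty\tau^{-1}e^{-t/\tau}\,T_t\,dt,\qquad
\partial_\xi f(x)=f(x\xi)-f(x).
\]
Thus $T_t\chi_S=e^{-t|S|}\chi_S$. All of these operators commute, and none increases the degree.

\section{The Uniform Distribution}\label{sec:uniform}

In this section $Q$ is uniform on $\{-1,1\}^n$. We prove the following.

\begin{theorem}\label{thm:main}
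There is an absolute constant $C$ with the following property. Let $P$ be any distribution on $\{-1,1\}^n$ and let $\delta=\delta_{k^C}(P,Q)$.
\begin{enumerate}
\item[(i)] There is a $k$-wise independent $\mu$ with $\TV(P,\mu)\le5\delta$.
\item[(ii)] For each $M>1$ there is a $k$-wise independent $\mu$ such that $P(A)\le M\mu(A)+7\delta^2/(M-1)$ for all events $A$.
\end{enumerate}
\end{theorem}

The theorem will follow from our main technical lemma. Figure~\ref{fig:construction} shows the construction behind it.

\begin{lemma}\label{lem:major}
Let $q\ge0$ have degree at most $k$. There is a polynomial $u$ of degree at most $k^C$ with
\[
u\ge\min(q,1)\text{ pointwise},\qquad \E u\le\E q,\qquad \E u^2\le25\,\E q .
\]
\end{lemma}

\begin{figure}[ht]
\begin{center}
\fbox{\parbox{6.1in}{\small
\begin{enumerate}
\item If $\E q\ge1$, take $u=1$. If $\E q^2\le25\,\E q$, take $u=q$. Otherwise continue, with $\ell=\Theta(k)$.
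\item Smooth $q$ to obtain $W$ (Lemma~\ref{lem:smooth}), and set $\psi=(1-e^{-W/26})^\ell$.
\item Approximate $\psi$ in $L_{10}$ by a low-degree polynomial $\Psi$ (Lemma~\ref{lem:cutoff}).
\item With $H$ the univariate polynomial of Lemma~\ref{lem:taylor}, take $u=H(q)\,(1-\Psi^2)^2+2\Psi^2$.
\end{enumerate}}}
\end{center}
\vspace{-.15in}
\caption{Construction of the majorant $u$.}\label{fig:construction}
\end{figure}

We use three standard facts.

\begin{fact}[Hypercontractivity {\cite[Chapters 9 and 10]{ODonnell14}}]\label{fact:hyper}
Let $f$ have degree at most $k$. Under a product measure in which every symbol has probability at least $\alpha$, we have $\|f\|_2\le(4/\alpha)^{k/2}\|f\|_1$. On the uniform cube, $\|f\|_2\le3^k\|f\|_1$ and $\|f\|_r\le r^{k/2}\|f\|_2$ for $r\ge2$; also $\|f\|_4\le3^{k/2}\|f\|_2$.
\end{fact}

\begin{fact}\label{fact:markov}
If $g$ is a univariate polynomial of degree at most $k$ and $I$ is an interval, then $\max_I|g|\le8k^2|I|^{-1}\int_I|g|$.
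\end{fact}
\begin{proof}
Markov's inequality for polynomials gives $|g'|\le2k^2\max_I|g|/|I|$ on $I$. Hence $|g|$ is at least half its maximum on a subinterval of length $|I|/(4k^2)$.
\end{proof}

\begin{fact}[Switching lemma \cite{Hastad86}, as in {\cite[Lemma 1]{Thapen22}}]\label{fact:switch}
Consider a DNF of width at most $s$. Leave each variable free with probability $p<1/9$, and set it uniformly otherwise. Except with probability $(9ps)^h$, the free variables admit a decision tree of height less than $h$ in which each leaf either satisfies some term or falsifies every term.
\end{fact}

\subsection{Smoothing a Nonnegative Polynomial}

Our first goal is a majorant of $q$, up to a factor $O(k^2)$, whose finite differences are small at every point. We begin with a lemma on the influence of one variable among many.

\begin{lemma}\label{lem:one}
Let $\xi_1,\dots,\xi_N$ be i.i.d., and let $X$ be a real random variable such that the pairs $(X,\xi_i)$ all have the same law. If $\|X\|_2\le M\|X\|_1$ with $M\ge2$, then
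\[
\E\big|\E[X\mid\xi_1]-\E X\big|=O\big(\sqrt{\log(M)/N}\big)\,\|X\|_1 .
\]
\end{lemma}
\begin{proof}
Let $b(\xi_1)\in\{-1,1\}$ be the sign of $\E[X\mid\xi_1]-\E X$, and let $S=\sum_i(b(\xi_i)-\E b)$. The left side equals $\E[XS]/N$. For any $\theta>0$, H\"older's inequality gives
\[
\E|XS|\le\theta\|X\|_1+\|X\|_2\|S\|_4\,\Pr[|S|>\theta]^{1/4}.
\]
We have $\|S\|_4=O(\sqrt N)$ and $\Pr[|S|>\theta]\le2e^{-\theta^2/(2N)}$. Take $\theta=\sqrt{8N\ln M}$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $Z$ be a real polynomial of degree at most $k$. Let $0<\tau\le1$, let $N\ge2$ be an integer, and put $\sigma=\tau/N^2$. For every $x$,
\[
\E_{\xi\sim\cN_\sigma}\big|\partial_\xi R_\tau Z(x)\big|\le
O\Big(\frac{k^2}{N}+\sqrt{\frac{k\log(16/\sigma)}{N}}\Big)\,R_\tau|Z|(x).
\]
\end{lemma}
\begin{proof}
At any point, $T_tZ$ is a polynomial of degree at most $k$ in $e^{-t}$. Apply Fact~\ref{fact:markov} on $[e^{-\tau},1]$, which has length at least $\tau/2$. This gives, pointwise,
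\begin{equation}\label{eq:small-t}
|T_tZ|\le\frac{16k^2}{\tau}\int_0^\tau T_{t'}|Z|\,dt'\le44k^2R_\tau|Z|\qquad(0\le t\le\tau).
\end{equation}
A change of variable in the definition of $R_\tau$ shows that
\begin{equation}\label{eq:shift}
T_\sigma R_\tau=e^{\sigma/\tau}\int_\sigma^\infty\tau^{-1}e^{-t/\tau}T_t\,dt,
\qquad\text{and so}\qquad T_\sigma R_\tau|Z|\le2R_\tau|Z| .
\end{equation}
Write $\Lambda=R_\tau|Z|(x)$. By \eqref{eq:small-t} and \eqref{eq:shift},
\[
|T_\sigma R_\tau Z(x)-R_\tau Z(x)|\le(e^{\sigma/\tau}-1)\Lambda+44k^2(\sigma/\tau)\Lambda=O(k^2/N^2)\Lambda .
\]
It remains to bound $\E_\xi|R_\tau Z(x\xi)-T_\sigma R_\tau Z(x)|$, which is at most
\[
\int_0^\infty\tau^{-1}e^{-t/\tau}\Delta(t)\,dt,\qquad\text{where}\quad\Delta(t)=\E_\xi\big|T_tZ(x\xi)-T_{t+\sigma}Z(x)\big| .
\]
For $t<N\sigma=\tau/N$, the same two displays give $\Delta(t)\le2\E_\xi|T_tZ(x\xi)|\le176k^2\Lambda$. This range contributes $O(k^2/N)\Lambda$.

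For $t\ge N\sigma$, take independent $\xi_1,\dots,\xi_N\sim\cN_\sigma$ and $\xi'\sim\cN_{t+\sigma-N\sigma}$, and let $X=Z(x\xi_1\cdots\xi_N\xi')$. Then $\Delta(t)=\E|\E[X\mid\xi_1]-\E X|$ and $\|X\|_1=T_{t+\sigma}|Z|(x)$. The variable $X$ is a polynomial of degree at most $k$ in a sample from $\cN_{t+\sigma}$, under which each sign has probability at least $\sigma/4$. By Fact~\ref{fact:hyper}, Lemma~\ref{lem:one} applies with $M=(16/\sigma)^{k/2}$. Hence
\[
\Delta(t)=O\big(\sqrt{k\log(16/\sigma)/N}\big)\,T_{t+\sigma}|Z|(x).
\]
Integrate over $t$ and use \eqref{eq:shift}.
\end{proof}

\begin{lemma}\label{lem:smooth}
Let $j\ge1$ be an integer and put $\tau=1/(52k^2j)$. There is $\sigma\in(0,1)$ with $1/\sigma\le(kj)^{O(1)}$ such that the following holds. For every nonzero $q\ge0$ of degree at most $k$, the function $W=R_\tau^{\,j}R_1q$ is strictly positive and satisfies:
\begin{enumerate}
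\item[(a)] $W\ge q/(52k^2)$ pointwise;
\item[(b)] for every $x$ and $1\le a\le j$, with $\xi_1,\dots,\xi_a\sim\cN_\sigma$ independent,
\[
\E\big|\partial_{\xi_1}\cdots\partial_{\xi_a}W(x)\big|\le(32j^2)^{-a}\,W(x).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Positivity holds because $\cN_t$ has full support for $t>0$.

For (a), fix $x$ and write $T_tq(x)=g(e^{-t})$. Then $g$ has degree at most $k$ and is nonnegative on $(0,1]$. Let $G\ge q(x)$ be its maximum on $[1/e,1]$. For $0\le\theta\le1/(26k^2)$, Fact~\ref{fact:markov} gives
\[
T_\theta R_1q(x)\ge\int_{1/e}^{e^{-\theta}}g\ge\frac{G}{13k^2}-\theta G\ge\frac{q(x)}{26k^2}.
\]
Now $R_\tau^{\,j}=\E\,T_\Theta$ for a random $\Theta\ge0$ with mean $j\tau=1/(52k^2)$. With probability at least $1/2$ we have $\Theta\le1/(26k^2)$, and (a) follows.

For (b), take $N=ck^2j^5$ for a large integer constant $c$, and let $\sigma=\tau/N^2$. The factor in Lemma~\ref{lem:step} is then at most $\eta=1/(32j^2)$. Put $W_i=R_\tau^{\,i}R_1q$. We show by induction on $a$ that, pointwise and for all $i\ge a$,
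\[
\E|\partial_{\xi_1}\cdots\partial_{\xi_a}W_i|\le\eta^aW_i .
\]
This is trivial for $a=0$. For $a\ge1$, fix $\xi_2,\dots,\xi_a$ and apply Lemma~\ref{lem:step} to $Z=\partial_{\xi_2}\cdots\partial_{\xi_a}W_{i-1}$. Averaging over $\xi_2,\dots,\xi_a$ bounds the left side by $\eta R_\tau\E|Z|\le\eta^aR_\tau W_{i-1}=\eta^aW_i$.
\end{proof}

\subsection{A Low-Degree Cutoff}

Next we show that property (b) forces $e^{-W}$ to have a very small Fourier tail.

\begin{lemma}\label{lem:tail}
Let $s\ge1$ be an integer and $j=216s^2$. Suppose $W>0$ satisfies Lemma~\ref{lem:smooth}(b), and let $\omega=e^{-W}$. Then
\[
\sum_{|S|\ge1/\sigma}\hat\omega(S)^2\le8\cdot2^{-s}.
\]
\end{lemma}
\begin{proof}
Choose a uniform $x$ and independent $\xi_1,\dots,\xi_j\sim\cN_\sigma$. For $v\in\{0,1\}^j$ let
\[
x^v=x\prod_i\xi_i^{v_i},\qquad h(v)=W(x^v),\qquad F(v)=e^{-h(v)} .
\]
Apply to $F$ a random restriction that leaves a set $R\subseteq[j]$ of variables free, each with probability $p=1/(18s)$. Let $\Gamma$ be the Fourier weight of the restricted function above degree $2s$. We bound $\E\Gamma$ from both sides.

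\medskip\noindent\emph{Lower bound.}
Let $I_S=\{i:\chi_S(\xi_i)=-1\}$. Since $\chi_S(x^v)=\chi_S(x)\prod_{i\in I_S}(-1)^{v_i}$, averaging first over $x$ gives
\[
\E\Gamma=\sum_S\hat\omega(S)^2\,\Pr\big[|I_S\cap R|>2s\big].
\]
If $|S|\ge1/\sigma$, each $i$ lies in $I_S$ independently with probability $(1-e^{-\sigma|S|})/2\ge1/4$. Then $|I_S\cap R|$ is binomial with mean at least $jp/4=3s$. It is therefore at least $3s$ with probability at least $1/2$. So $\E\Gamma$ is at least half the sum in the statement.

\medskip\noindent\emph{Most vertices have few heavy directions.}
For $T\subseteq[j]$ let $c_T(v)=\big(\prod_{i\in T}\partial_{\xi_i}\big)W(x^v)$. Because $\xi_i^2=1$, we have the expansion
\begin{equation}\label{eq:mobius}
h(v\oplus z)=\sum_{T\subseteq[j]}c_T(v)\prod_{i\in T}z_i\qquad(z\in\{0,1\}^j).
\end{equation}
Call a nonempty $T$ \emph{heavy at $v$} if $|c_T(v)|>(8j)^{-|T|}h(v)$. Let $K(v)$ be the union of a maximal family of disjoint sets that are heavy at $v$. Call $v$ \emph{good} if $|K(v)|\le s$.

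Fix $v$. The point $x^v$ is uniform and independent of $\xi_1,\dots,\xi_j$; condition on it. By (b) and Markov's inequality, $T$ is heavy with probability at most $(4j)^{-|T|}$. These events are independent for disjoint sets $T$. Summing over all families $\mathcal T$ of disjoint nonempty sets,
\[
\E\,2^{|K(v)|}\le\sum_{\mathcal T}\prod_{T\in\mathcal T}(2j)^{-|T|}
\le\exp\Big(\sum_{T\ne\emptyset}(2j)^{-|T|}\Big)\le\exp(\sqrt e-1)\le2 .
\]
So $v$ fails to be good with probability at most $2\cdot2^{-s}$.

\medskip\noindent\emph{Each vertex lies in a flat subcube.}
Let $C_v$ be the subcube of points that agree with $v$ on $K(v)$. On $C_v$ use the coordinates $z_i$, $i\notin K(v)$, of \eqref{eq:mobius}. Give functions on $C_v$ the norm
\[
\Big\|\sum_Ta_T\prod_{i\in T}z_i\Big\|_*=\sum_T4^{|T|}|a_T| ,
\]
which is submultiplicative because $z_i^2=z_i$. By maximality, no set disjoint from $K(v)$ is heavy at $v$. Therefore
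\[
\|h-h(v)\|_*\le\big((1+1/(2j))^j-1\big)h(v)\le h(v),
\qquad\text{so}\qquad
\|F\|_*\le e^{-h(v)}e^{\|h-h(v)\|_*}\le1 .
\]
Dropping the terms of degree above $s$ gives a polynomial $F_v$ of degree at most $s$ with $|F-F_v|\le4^{-s}$ on $C_v$.

\medskip\noindent\emph{Upper bound.}
Fix $x$ and the $\xi_i$. The subcubes $C_v$, for good $v$, are the terms of a DNF of width at most $s$. By Fact~\ref{fact:switch}, except with probability $2^{-s}$ the restriction admits a decision tree of height less than $s$ in which each leaf either lies inside one of these subcubes or misses all of them. On a leaf inside $C_v$, approximate $F$ by $F_v$. On the remaining leaves approximate $F$ by $0$; these contain no good vertex, since $v\in C_v$. The approximant has degree at most $2s$, and $0\le F\le1$.

Hence, when the tree exists, $\Gamma$ is at most $16^{-s}$ plus the fraction of vertices of the restricted cube that are not good. In every case $\Gamma\le1$. A uniform point of the randomly restricted cube is uniform in $\{0,1\}^j$, so
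\[
\E\Gamma\le2^{-s}+16^{-s}+2\cdot2^{-s}\le4\cdot2^{-s}.\qedhere
\]
\end{proof}

Approximation in $L_2$ is not enough for us, since we will multiply the approximant by other polynomials. The next lemma, proved in Appendix~\ref{app:heat}, lets us pass to $L_{10}$.

\begin{lemma}\label{lem:heat}
Let $0<t\le1$ and $\kappa=(t/25)^3$. For every real $f$ and integer $D\ge0$ there is a real polynomial $g$ of degree at most $D$ with $\|T_tf-g\|_{10}\le\kappa^{-1}e^{-\kappa D}\|f\|_{10}$.
\end{lemma}

\begin{lemma}\label{lem:cutoff}
Let $r\ge1$ be an integer, $s=18r$ and $j=216s^2$, and let $W$ be as in Lemma~\ref{lem:smooth}. For every $\lambda>0$ there is a polynomial $g$ of degree $(kr)^{O(1)}$ with $\|e^{-\lambda W}-g\|_{10}\le3\cdot2^{-r}$. The degree bound does not depend on $\lambda$.
\end{lemma}
\begin{proof}
Property (b) is invariant under scaling, so Lemma~\ref{lem:tail} applies to $\omega=e^{-\lambda W}$. Let $t=2^{-9}\sigma$ and $E=(I-T_t)^r\omega$. Then $\|E\|_\infty\le2^r$. Splitting the spectrum at $1/\sigma$ gives
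\[
\|E\|_2^2\le(t/\sigma)^{2r}+8\cdot2^{-s}=9\cdot2^{-18r}.
\]
Thus $\|E\|_{10}^{10}\le2^{8r}\|E\|_2^2\le9\cdot2^{-10r}$, and $\|E\|_{10}\le2\cdot2^{-r}$. Expanding the $r$th power shows that $\omega-E=T_tf$ for some $f$ with $\|f\|_\infty\le2^r$. Lemma~\ref{lem:heat}, with $D=\lceil\kappa^{-1}(2r+\ln(1/\kappa))\rceil$, approximates $T_tf$ to within $2^{-r}$.
\end{proof}

\subsection{Assembling the Majorant}

The last ingredient is a univariate polynomial that lies above $\min(t,1)$ and exceeds $\min(t,9)$ very little until $t$ is large. Here we follow the Taylor argument of \cite{KNW08}.

\begin{lemma}\label{lem:taylor}
For integers $\ell,B\ge1$, let $J=128\ell^2B$. There is a polynomial $H$ of degree at most $J+1$ such that, for all $t\ge0$,
\[
\min(t,1)\le H(t)\le\min(t,9)+3\cdot2^{-\ell}(1+t)e^{t/B}
\qquad\text{and}\qquad H(t)\le3(1+t)^{J+1}.
\]
\end{lemma}
\begin{proof}
Let $\nu$ be the probability density on $\R$ proportional to $(\sin(4y)/(4y))^{2\ell}$. Before normalization, its mass on $|y|\le1/4$ is at least $2^{-\ell}/2$, and its mass on $|y|\ge1$ is at most $2\cdot16^{-\ell}$. So $\nu$ has mass at most $2^{-\ell}$ on $|y|\ge1$.

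Let $\phi$ be the convolution of $\nu$ with the indicator of $\{|y|\ge2\}$. Then $\phi$ is even and takes values in $[0,1]$. It is at most $2^{-\ell}$ for $|y|\le1$ and at least $1-2^{-\ell}$ for $|y|\ge3$. It is entire of exponential type $c=8\ell$, so Bernstein's inequality \cite[Chapter 11]{Boas54} gives $|\phi^{(i)}|\le c^i$ on $\R$.

The function $G(t)=t+(1-t)\phi(\sqrt t)$ is a convex combination of $t$ and $1$. Checking the ranges $t\le1$, $1\le t\le9$ and $t\ge9$ gives
\[
\min(t,1)\le G(t)\le\min(t,9)+2^{-\ell}(1+t),\qquad G(t)\le1+t .
\]
The Taylor polynomial of $\phi$ at $0$ of degree less than $2J$ has the form $\pi(y^2)$. Its error satisfies
\[
|\phi(\sqrt t)-\pi(t)|\le\rho(t):=(c^2t)^J/(2J)! .
\]
Define $H(t)=t+(1-t)\pi(t)+(1+t)\rho(t)$, so that $G\le H\le G+2(1+t)\rho$. We have $J=2c^2B$, $(2J)!\ge J^JJ!$ and $t^J\le J!B^Je^{t/B}$. Hence $\rho(t)\le2^{-J}e^{t/B}$ and $\rho(t)\le t^J$, and both claims follow.
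\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:major})]
By Step 1 of Figure~\ref{fig:construction}, we may assume $\E q<1$ and $\|q\|_2>5\sqrt{\E q}$. Let $\beta=\E(q-9)_+$ be the mass in the tail of $q$. Removing this mass will pay for all of our errors, so we first show that it is not too small.

Since $5\sqrt{\E q}<\|q\|_2\le3^k\E q$, we have $\E q\ge9^{-k}$. Since $\|\min(q,9)\|_2\le3\sqrt{\E q}$, we have $\|(q-9)_+\|_2^2\ge\E q\ge9^{-k}$. On the other hand, H\"older's inequality and Fact~\ref{fact:hyper} give
\[
\|(q-9)_+\|_2^2\le\beta^{2/3}\|q\|_4^{4/3}\le\beta^{2/3}\,9^k .
\]
Therefore
\begin{equation}\label{eq:beta}
3^{-6k}\le\beta\le\E q<1 .
\end{equation}

Let $\ell$ be a sufficiently large constant multiple of $k$, let $B=676k^2$, and take $H$ and $J=O(k^4)$ from Lemma~\ref{lem:taylor}. By Fact~\ref{fact:hyper},
\begin{equation}\label{eq:Hnorm}
\|H(q)\|_{10}\le3\,\|1+q\|_{10(J+1)}^{J+1}\le2^{O(kJ\log J)} .
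\end{equation}
Let $r$ be a sufficiently large constant multiple of $k^6$, and take $W$ as in Lemma~\ref{lem:cutoff}. Put $\psi=(1-e^{-W/26})^\ell$. Expanding the power and applying Lemma~\ref{lem:cutoff} to each nonconstant term gives a polynomial $\Psi$ of degree $k^{O(1)}$ with $\|\Psi-\psi\|_{10}\le3\cdot2^{\ell-r}$. Define
\[
u=H(q)(1-\Psi^2)^2+2\Psi^2,\qquad u_0=H(q)(1-\psi^2)^2+2\psi^2 .
\]
The degree of $u$ is $k^{O(1)}$. Both $H(q)$ and $1$ are at least $\min(q,1)$, so
\[
u\ge\min(q,1)\big((1-\Psi^2)^2+2\Psi^2\big)=\min(q,1)(1+\Psi^4)\ge\min(q,1).
\]

Next we compare $u$ with $u_0$. Since $0\le\psi\le1$, we have pointwise
\[
|u-u_0|\le O(1)\,|\Psi-\psi|\,(1+|\Psi|)^3\,(1+H(q)).
\]
Apply H\"older's inequality with each of the five factors in $L_{10}$, noting that $\|\Psi\|_{10}\le2$. By \eqref{eq:beta}, \eqref{eq:Hnorm} and the choice of $r$, we get $\|u-u_0\|_2\le\beta/8$.

It remains to bound $u_0$. By Lemma~\ref{lem:smooth}(a),
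\[
(1-\psi^2)^2\le\min\big(1,\,4\ell^2e^{-W/13}\big)\le\min\big(1,\,4\ell^2e^{-q/B}\big).
\]
Also $\psi\le2^{-\ell}$ wherever $W\le13$. With Lemma~\ref{lem:taylor}, these give
\[
0\le u_0\le\min(q,9)+2\cdot\mathbf 1[W>13]+e_0,\qquad e_0=12\ell^22^{-\ell}(1+q)+2\cdot4^{-\ell}.
\]
Since $\|1+q\|_2\le2\cdot3^k$, the choice of $\ell$ and \eqref{eq:beta} give $\|e_0\|_2\le\beta/8$. The function $W$ is an average of translates of $q$. So $\E(W-9)_+\le\beta$ by Jensen's inequality, and $\Pr[W>13]\le\beta/4$. We conclude that
\begin{align*}
\E u&\le(\E q-\beta)+\beta/2+\beta/4\le\E q,\\
\|u\|_2&\le3\sqrt{\E q}+\sqrt\beta+\beta/4\le5\sqrt{\E q}.\qedhere
\end{align*}
\end{proof}

We state the duality step for a general null distribution, since we will use it again.

\begin{lemma}\label{lem:dual}
Let $Q$ be a product distribution on a finite space, let $P$ be arbitrary, and let $M\ge1$. There is a $k$-wise independent $\mu$ such that, for every function $f$ with values in $[0,1]$,
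\[
\E_Pf-M\,\E_\mu f\le\sup\{\E_P\min(q,1)-M\,\E_Qq\ :\ q\ge0,\ \deg q\le k\}.
\]
\end{lemma}
\begin{proof}
The left side is bilinear in $(\mu,f)$, and both range over polytopes. By the minimax theorem, it suffices to find a suitable $\mu$ for each fixed $f$. By linear programming duality, the maximum of $\E_\mu f$ over $k$-wise independent $\mu$ equals the minimum of $\E_Qq$ over $q\ge f$ of degree at most $k$. An optimal $q$ satisfies $q\ge0$ and $f\le\min(q,1)$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
Let $q\ge0$ have degree at most $k$, and take $u$ from Lemma~\ref{lem:major}. By the definition of $\delta$,
\begin{equation}\label{eq:key}
\E_P\min(q,1)\le\E_Pu\le\E_Qu+\delta\|u\|_2\le\E_Qq+5\delta\sqrt{\E_Qq}.
\end{equation}
For $M=1$, polynomials with $\E_Qq\ge1$ contribute at most $0$ to the supremum in Lemma~\ref{lem:dual}, and all others contribute at most $5\delta$. This proves (i). For $M>1$, the supremum is at most
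\[
\max_{y\ge0}\big(5\delta y-(M-1)y^2\big)=\frac{25\delta^2}{4(M-1)},
\]
which proves (ii).
\end{proof}

\section{General Product Distributions}\label{sec:product}

Now let $Q=Q_1\times\cdots\times Q_n$, with $n\ge2$, be a product distribution in which every symbol has probability at least $\alpha$, where $0<\alpha\le1/2$.

\begin{theorem}\label{thm:product}
There is an absolute constant $C'$ such that both parts of Theorem~\ref{thm:main} hold for $Q$, with $\delta=\delta_D(P,Q)$ for $D=\lceil k\log(n/\alpha)\rceil^{C'}$, and with $1/n$ added to each bound. If $P$ and $Q$ are invariant under a group of coordinate permutations, then $\mu$ can be taken to be invariant too.
\end{theorem}
\begin{proof}
For each $i$, partition $[0,1)$ into intervals $I_{i,a}$ of length $Q_i(a)$, one for each symbol $a$. Let $b=\lceil\log(2n^2/\alpha)\rceil$. Encode $x$ by choosing independent uniform points in the intervals $I_{i,x_i}$ and keeping the first $b$ binary digits of each. Call the result $z\in\{0,1\}^{nb}$. If $x\sim Q$, then $z$ is uniform.

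Given $q\ge0$ of degree at most $k$, put $\tilde q(z)=\E_Q[q(x)\mid z]$. This is nonnegative, has mean $\E_Qq$, and has degree at most $kb$. For any fixed $x$, the dyadic interval specified by the $i$th block of $z$ lies inside $I_{i,x_i}$ except with probability $2^{1-b}/\alpha\le1/n^2$. When this holds for every $i$, the string $z$ determines $x$ and $\tilde q(z)=q(x)$.

Apply Lemma~\ref{lem:major} to $\tilde q$ to obtain $\tilde u$, and let $u(x)=\E[\tilde u(z)\mid x]$. Then $u$ has degree at most $(kb)^C\le D$, and $u\ge\min(q,1)-1/n$ pointwise. Moreover $\E_Qu\le\E_Qq$, and $\E_Qu^2\le25\,\E_Qq$ by Jensen's inequality. So \eqref{eq:key} holds with an additional $1/n$, and Lemma~\ref{lem:dual} finishes the proof as before. Averaging $\mu$ over the group preserves $k$-wise independence and both bounds.
\end{proof}

For sequences of distributions this has a simple form. Recall that $P_n$ is \emph{contiguous to} $\mu_n$ if $\mu_n(A_n)\to0$ implies $P_n(A_n)\to0$.

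\begin{corollary}\label{cor:contig}
Let $k=k(n)$, and let $D$ be as in Theorem~\ref{thm:product}. If $\delta_D=o(1)$, then $P_n$ is within distance $o(1)$ of a $k$-wise independent distribution. If $\delta_D=O(1)$, then $P_n$ is contiguous to a $k$-wise independent distribution.
\end{corollary}
\begin{proof}
The first claim is part (i). For the second, let $\mu^{(i)}$ be given by part (ii) with $M=1+2^i$, and put $\mu=\sum_{i\ge1}2^{-i}\mu^{(i)}$. This is $k$-wise independent. For every $i$ and every event $A$,
\[
P_n(A)\le2^i(1+2^i)\mu(A)+7\delta_D^2\,2^{-i}+1/n .
\]
Let $n\to\infty$ and then $i\to\infty$.
\end{proof}

Conversely, a $k$-wise independent distribution has $\delta_k=0$. Suppose $\alpha\ge n^{-O(1)}$. Then the following two conditions are equivalent: $P_n$ is $o(1)$-close to a distribution with $\delta_D=o(1)$ for some $D=n^{\Omega(1)}$; and $P_n$ is $o(1)$-close to an $n^{\Omega(1)}$-wise independent distribution.

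\section{Lower Bounds}\label{sec:lower}

We say that $k$-wise independence \emph{$\eps$-fools} $f$ if $|\E_\mu f-\E_Qf|\le\eps$ for every $k$-wise independent $\mu$. The following is immediate from Theorems~\ref{thm:main} and \ref{thm:product}, whose proofs apply to all $[0,1]$-valued functions.

\begin{theorem}\label{thm:transfer}
Suppose $f$ takes values in $[0,1]$ and is $\eps$-fooled by $k$-wise independence. With $D$ as in Theorem~\ref{thm:product}, and for every $M>1$,
\[
|\E_Pf-\E_Qf|\le5\delta_D+\eps+\frac1n,\qquad
\E_Pf\le M(\E_Qf+\eps)+\frac{7\delta_D^2}{M-1}+\frac1n .
\]
If $Q$ is uniform on the cube, we may take $D=k^C$ and omit the terms $1/n$.
\end{theorem}

For example, on the uniform cube, $\eps^{-O(1)}$-wise independence $\eps$-fools halfspaces \cite{DGJSV10} and signs of quadratic polynomials \cite{DKN10}. Such tests therefore have advantage at most $5\delta_D+\eps$ for some $D=\eps^{-O(1)}$.

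We turn to circuits with unbounded fan-in AND and OR gates. On the uniform cube, $(\log m)^{O(d)}\log(1/\eps)$-wise independence $\eps$-fools circuits of depth $d$ and size $m$ \cite{Braverman10,HarshaS19}.

\begin{corollary}\label{cor:ac0}
Let $Q$ be a product distribution on $\{0,1\}^n$, and let $f$ be computed by a circuit of depth $d$ and size $m$. The bounds of Theorem~\ref{thm:transfer} hold with $\eps=1/n$ and $D=(\log(mn/\alpha))^{O(d)}$.
\end{corollary}
\begin{proof}
Use the encoding from the proof of Theorem~\ref{thm:product}, now with $b=\lceil\log(4n^2)\rceil$. If $x$ is $k$-wise independent with respect to $Q$, then $z$ is a $k$-wise independent string of unbiased bits. Each $x_i$, and its negation, can be recovered from the $i$th block of $z$ by a DNF of size $n^{O(1)}$, with error probability at most $2^{-b}$. Composing $f$ with these decoders gives a circuit of depth $d+2$ and size $m+n^{O(1)}$, which is $1/(2n)$-fooled for $k=(\log(mn))^{O(d)}$. Decoding errors contribute at most $1/(4n)$ under each of the two distributions. So $f$ is $(1/n)$-fooled, and Theorem~\ref{thm:transfer} applies.
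\end{proof}

As an illustration, consider the symmetric stochastic block model on $N$ vertices, with constant parameters $c\ge2$, $a>0$ and $\lambda$. Each vertex receives a uniform label in $[c]$. An edge appears with probability $(1+(c-1)\lambda)a/N$ if its endpoints have the same label, and with probability $(1-\lambda)a/N$ otherwise. The null distribution is $G(N,a/N)$. Below the Kesten--Stigum threshold, that is, when $a\lambda^2<1$, it is known that $\delta_D=O(1)$ for some $D=N^{\Omega(1)}$ \cite{HS17,BBKMW21}. Corollaries~\ref{cor:contig} and \ref{cor:ac0} give the following.

\begin{corollary}
Suppose $a\lambda^2<1$. There is $\gamma>0$ such that the block model is contiguous to a random graph whose edges are $\lfloor N^\gamma\rfloor$-wise independent with marginal $a/N$. Moreover, for fixed $d$, if a circuit of depth $d$ and size $\exp(N^{\gamma/d})$ accepts $G(N,a/N)$ with probability $o(1)$, then it accepts the block model with probability $o(1)$.
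\end{corollary}

Finally we consider streaming algorithms. Some noise is necessary here, since a single bit of memory can compute parity. Let $P_\eta$ be obtained from $P$ by resampling each coordinate from $Q_i$, independently with probability $\eta$.

\begin{corollary}\label{cor:stream}
Consider a nonuniform algorithm with $s$ bits of memory that makes $p$ passes over the coordinates, in an arbitrary fixed order. Its acceptance probabilities under $P_\eta$ and under $Q$ differ by at most $5\delta_D(P,Q)+2/n$, for $D=(ps\log(n/\alpha)/\eta)^{O(1)}$.
\end{corollary}
\begin{proof}
We use the decomposition of Forbes and Kelley \cite{FK18}. By averaging, we may assume that the algorithm is deterministic. Let $T$ be the resampling operator. Sum over the possible memory states at the ends of the passes, and simulate the passes in parallel. This writes the output as a sum of at most $w=2^{ps}$ read-once branching programs of width $w$. Each has the form
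\[
F(x)=e^{\top}M_1(x_1)\cdots M_n(x_n)\,v ,
\]
where $e$ is a standard basis vector, $v\in\{0,1\}^w$, and the $M_i$ are transition matrices.

Expand $F$ in the Efron--Stein decomposition for $Q$. Group the sets of size at least $k$ by their $k$th smallest element $i$. This gives $F=F^{<k}+\sum_iH_iG_i$. Here $G_i=M_{i+1}\cdots M_nv\in[0,1]^w$, and $H_i$ is the sum of those components of $e^{\top}M_1\cdots M_i$ that are indexed by $k$-sets containing $i$.

By orthogonality, $\E_Q\|H_i\|_2^2\le1$, and the same holds under any $2k$-wise independent $\mu$. Since $H_i$ and $G_i$ depend on disjoint coordinates, $T(H_iG_i)=(1-\eta)^kH_i\,TG_i$. Also $\E_\mu TF^{<k}=\E_QF$. Hence
\[
|\E_\mu TF-\E_QF|\le n\sqrt w\,(1-\eta)^k .
\]
For $k=O((ps+\log n)/\eta)$, these errors sum to at most $1/n$. Apply Theorem~\ref{thm:transfer}, with $2k$ in place of $k$, to $T$ of the algorithm's output.
\end{proof}

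\appendix
\section{Appendix}
\subsection{Heat Smoothing in $L_{10}$}\label{app:heat}

We extend $T_t$ to complex $t$ by $T_t\chi_S=e^{-t|S|}\chi_S$. The following is a special case of a theorem of Liskevich and Perelmuter \cite{LP95}.

\begin{lemma}\label{lem:sector}
If $|\mathrm{Im}\,t|\le\frac34\mathrm{Re}\,t$, then $\|T_tf\|_{10}\le\|f\|_{10}$.
\end{lemma}
\begin{proof}
Let $\Upsilon(w)=|w|^8w$. Its derivative at $w$ in direction $v$ is $5|w|^8v+4|w|^6w^2\bar v$. The product of $v$ with the conjugate of this derivative is $5|w|^8|v|^2+4|w|^6\bar w^2v^2$. This number lies in the convex cone $\{|\arg|\le\arcsin(4/5)\}$, including $0$. Integrating along the segment from $b$ to $a$ shows that $(a-b)\overline{(\Upsilon(a)-\Upsilon(b))}$ lies in the same cone.

Write $t=\rho e^{i\varphi}$, so that $|\varphi|\le\arccos(4/5)$. Let $g=T_tf$, and let $g_m$ be $g$ with its $m$th input flipped. Then
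\[
\frac{d}{d\rho}\E|g|^{10}=-\frac{10}{4}\sum_{m=1}^n\E\,\mathrm{Re}\Big(e^{i\varphi}(g-g_m)\overline{(\Upsilon(g)-\Upsilon(g_m))}\Big)\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof (of Lemma~\ref{lem:heat})]
On the closed unit disc, define
\[
z(\zeta)=\zeta\exp\big(-24(1-\zeta)^{1/3}\big),\qquad
\Phi(\zeta)=\sum_Sz(\zeta)^{|S|}\hat f(S)\chi_S ,
\]
using the principal branch. The function $\Phi$ is holomorphic in the open disc and continuous up to the boundary.

For $\zeta=e^{i\theta}$ with $|\theta|\le\pi$, we have $\Phi(\zeta)=T_wf$, where $w=-i\theta+24(1-\zeta)^{1/3}$. The cube root has argument at most $\pi/6$ in absolute value, and modulus at least $(2|\theta|/\pi)^{1/3}\ge|\theta|/\pi$. So $\mathrm{Re}\,w\ge6|\theta|$, and
\[
|\mathrm{Im}\,w|\le\Big(\frac16+\frac1{\sqrt3}\Big)\mathrm{Re}\,w\le\frac34\mathrm{Re}\,w .
\]
By Lemma~\ref{lem:sector}, $\|\Phi(\zeta)\|_{10}\le\|f\|_{10}$ on the unit circle. Write $\Phi(\zeta)=\sum_m\Phi_m\zeta^m$. Cauchy's integral formula gives $\|\Phi_m\|_{10}\le\|f\|_{10}$ for all $m$. Each $\Phi_m$ is real, and it has degree at most $m$ because $z(0)=0$.

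The function $z$ increases from $0$ to $1$ on $[0,1]$, and $-\ln z(1-\kappa)\le2\kappa+24t/25\le t$. Hence $z(\zeta_0)=e^{-t}$ for some $0<\zeta_0\le1-\kappa$, and $\Phi(\zeta_0)=T_tf$. The Taylor polynomial $g=\sum_{m\le D}\Phi_m\zeta_0^m$ has degree at most $D$, and
\[
\|T_tf-g\|_{10}\le\sum_{m>D}(1-\kappa)^m\|f\|_{10}\le\kappa^{-1}e^{-\kappa D}\|f\|_{10}.\qedhere
\]
\end{proof}

\end{document}
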